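\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\compl}{\mathrm{c}}
\newcommand{\wX}{\widetilde{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
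\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\gr}{gr}

\title[$\Sigma$-invariants of dual complexes]{$\Sigma$-invariants and twisted homology jump loci of dual complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the dual complex of a projective normal crossing degeneration over a discrete valuation ring of any characteristic. We determine the Bieri--Neumann--Strebel--Renz invariants $\Sigma^q(X;\R)$ in every degree. The main theorem says that the harmonic representative of a real cohomology class is a perfect Morse function: the Novikov complex is chain homotopy equivalent to the direct sum of its local contributions. Hence every $\Sigma^q(X;\R)$ is a finite union of rational polyhedra, and the homology jump loci of $X$, twisted by any complex representation, are finite unions of translated subtori. In degree one we prove a non-archimedean analogue of Delzant's theorem on K\"ahler groups. Up to finitely many rational points, the complement of $\Sigma^1$ is a finite disjoint union of great spheres pulled back from free quotients. The proofs use only the Hodge index theorem, and they also apply to $2$-complexes at the threshold of \.Zuk's spectral criterion.
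\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\cY$ be a regular projective model of a smooth variety $Y$ over a discretely valued field, with simple normal crossing special fiber. The \emph{dual complex} $X$ records how the components of that fiber meet. If the field is complete, and the model is semistable or the residue characteristic is $0$, then $X$ is a deformation retract of the Berkovich space of $Y$ \cite{Be,NX}. The group $G=\pi_1(X)$ is thus a non-archimedean counterpart of a K\"ahler group. Examples include free groups, free abelian groups, and sufficiently small cocompact lattices in $\PGL_n(\Q_p)$ \cite{Mu}.

Liu and Suciu \cite{LS} bound the Bieri--Neumann--Strebel--Renz (BNSR) invariants of a finite complex by tropicalizing its twisted homology jump loci. They ask when such bounds are exact. For K\"ahler groups, they combine their bound with Delzant's computation of $\Sigma^1$ to restrict the twisted Alexander polynomials. In this paper we compute the invariants $\Sigma^q(X;\R)$ of dual complexes in all degrees, and we deduce the structure of all their complex twisted jump loci.

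The argument needs only a system of positive weights on $X$ that satisfies a local Hodge index inequality. We call such complexes \emph{Lorentzian} (Definition~\ref{def:lor}). Besides dual complexes, they include the finite $2$-complexes whose vertex links have spectral gap at least $1/2$.

\subsection{What is new in the proof}
A class $\chi\in H^1(X;\R)$ is represented by a height function on the universal cover. Morse theory bounds the Novikov homology of $\chi$ by contributions from the ascending links. In general, contributions at different heights cancel, so one gets only a sufficient condition for $\chi\in\Sigma^q$.

We show that there is no cancellation if the height function is harmonic. We weight each simplex of an ascending link by the product of the heights of its vertices. A Bochner formula then shows that a harmonic cochain on the link vanishes on every simplex that can be joined to a lower vertex, and that it stays harmonic on smaller links (Proposition~\ref{prop:key}). So these cochains, extended by zero, form a \emph{subcomplex} of the cochain complex of the universal cover, and this subcomplex splits according to height. The Hodge theory takes place in the finite links. It therefore applies to arbitrary modules over the Novikov ring, which need not be unitary or finite-dimensional.

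\subsection{BNSR invariants and homology jump loci}
The $\Sigma$-invariants were introduced in \cite{BNS,BR} and extended to spaces in \cite{FGS}. They need not be rationally defined \cite{BNS}. They are known in all degrees for right-angled Artin groups \cite{MMV}, and Kielak \cite{Ki} proved polyhedrality for several other classes of groups. Their comparison with jump loci goes back to Papadima and Suciu \cite{PS}.

For compact K\"ahler manifolds, Delzant \cite{De} computed $\Sigma^1$ using Simpson's Lefschetz theorem for the leaves of a holomorphic $1$-form \cite{Si}; see \cite{Li} for recent work on the quasi-projective case. The linearity of jump loci in complex geometry goes back to Green and Lazarsfeld \cite{GL}; see also \cite{Ar}. For a degeneration over the complex disc, $G$ is a quotient of a K\"ahler group, and Delzant's theorem gives some information on $\Sigma^1(G)$. This comparison is not available in mixed or positive characteristic.

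Our Bochner formula is a weighted version of Garland's \cite{Ga}, in the form developed in \cite{BS,Zu}. Cartwright \cite{Ca1,Ca2} studied dual complexes through their intersection numbers and a local Hodge index condition. The name ``Lorentzian'' follows \cite{BH}. Ascending links come from Bestvina and Brady \cite{BB}, and were studied for tropical varieties by Adiprasito and Bj\"orner \cite{AB}. The model for our splitting is the decomposition of the Morse--Novikov cohomology of a holomorphic $1$-form into local terms; see Kontsevich and Soibelman \cite{KS}.

\subsection{The main theorem}
Let $X$ be a Lorentzian complex with $\pi_1(X)=G$. Each $\chi\in H^1(X;\R)$ has a harmonic representative $df$, where $f$ is a function on the vertices of the universal cover $\wX$. Let $\wX_{\ge c}$ and $\wX_{>c}$ be the full subcomplexes on $\{f\ge c\}$ and $\{f>c\}$. Let $\Lambda_\chi$ be the Novikov completion of $\R G$.

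\begin{theoremalph}[Theorem~\ref{thm:split}, Corollary~\ref{cor:sigma}]
\label{thm:A}
For every $\chi\ne0$ there is a chain homotopy equivalence of $\Lambda_\chi$-complexes
\[
\Lambda_\chi\otimes_{\R G}C_*(\wX;\R)\simeq
\Lambda_\chi\otimes_{\R G}\bigoplus_{c\in\R}C_*(\wX_{\ge c},\wX_{>c};\R).
\]
Consequently, $\chi\in\Sigma^q(X;\R)$ if and only if $H_i(\wX_{\ge c},\wX_{>c};\R)=0$ for all $c$ and all $i\le q$. In particular, $\Sigma^q(X;\R)$ is a union of faces of a finite hyperplane arrangement that does not depend on $q$. For a dual complex, this arrangement is rational.
\end{theoremalph}

If $df$ vanishes on no edge, this is a converse to the Morse lemma of \cite{BB}: $\chi$ lies in $\Sigma^q(X;\R)$ exactly when all ascending links are $(q-1)$-acyclic over $\R$. At such classes the tropical bound is exact (Corollary~\ref{cor:generic}).

\subsection{Twisted jump loci}
For a representation $\sigma\colon G\to\GL_r(\C)$, set
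\[
\VV^i_d(X,L_\sigma)=\{\rho\in\Hom(G,\C^\times)\mid \dim H_i(X;L_\sigma\otimes L_\rho)\ge d\}.
\]
We omit $d$ when $d=1$.

\begin{theoremalph}[Theorem~\ref{thm:linear}]
\label{thm:B}
Let $X$ be a Lorentzian complex. For all $\sigma$, $i$ and $d$, the set $\VV^i_d(X,L_\sigma)$ is a finite union of translated subtori.
\end{theoremalph}

\subsection{The invariant in degree one}
Write $F_r$ for the free group of rank $r$, and $\rS(W)$ for the set of rays in a real vector space $W$.

\begin{theoremalph}[Theorem~\ref{thm:delzant}]
\label{thm:C}
Let $G$ be the fundamental group of a Lorentzian complex. There are finitely many epimorphisms $p_j\colon G\to F_{r_j}$ with $r_j\ge2$, and a finite set $E$ of rational points, such that
\[
\Sigma^1(G)^{\compl}=E\sqcup\bigsqcup_j\rS\bigl(p_j^*H^1(F_{r_j};\R)\bigr).
\]
\end{theoremalph}

The spheres are already detected by the untwisted jump loci, so the tropical bound for $\Sigma^1$ misses at most finitely many points. Theorem~\ref{thm:C} also restricts the twisted Alexander polynomials over every field (Corollary~\ref{cor:alex}).

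\subsection{Further directions}
Example~\ref{ex:DL} gives a Lorentzian complex for which $E$ is not symmetric and for which the analogue of Theorem~\ref{thm:B} fails in positive characteristic. We do not know whether this example is a dual complex. Our method also says nothing about torsion in Novikov homology.

\begin{question}
Let $X$ be a dual complex. Is $\Sigma^q(X;\R)^{\compl}$ a finite union of great spheres? Is $\Sigma^q(X;\Z)$ polyhedral for $q\ge2$?
\end{question}

\subsection{Organization}
Section~\ref{sec:lor} introduces Lorentzian complexes, and Section~\ref{sec:bnsr} fixes conventions on BNSR invariants. Section~\ref{sec:harm} contains the Bochner formula. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections~\ref{sec:split}, \ref{sec:jump} and \ref{sec:one}.

\section{Lorentzian complexes}
\label{sec:lor}

\subsection{The definition}
Let $X$ be a finite connected simplicial complex. We write $\tau\eta$ for the join of disjoint simplices. A \emph{function} is a real function on the vertices. A function on a link $\lk\tau$ is extended by zero.

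Suppose we are given a weight $w_\tau>0$ for each simplex of positive dimension, and a real number $a_{\tau,v}$ for each simplex $\tau$ and each vertex $v\in\tau$. For a nonempty simplex $\tau$ and a function $x$, put
\[
\deg_\tau x=\sum_{v\in\tau}a_{\tau,v}\,x(v)+\sum_{v\in\lk\tau}w_{\tau v}\,x(v).
\]
For functions $x,y$ on $\lk\tau$, put
\begin{equation}
\label{eq:form}
\begin{aligned}
\langle x,y\rangle_\tau&=\sum_{v\in\lk\tau}y(v)\deg_{\tau v}x\\
&=\sum_{v\in\lk\tau}a_{\tau v,v}\,x(v)y(v)+\sum_{(u,v)}w_{\tau uv}\,x(u)y(v).
\end{aligned}
\end{equation}
The last sum runs over ordered pairs of adjacent vertices of $\lk\tau$, so the form is symmetric. We say that $x$ is \emph{numerically trivial on $\tau$} if $\deg_\eta x=0$ for all $\eta\supseteq\tau$.

\begin{definition}
\label{def:lor}
The complex $X$, with these data, is \emph{Lorentzian} if the following hold for every nonempty simplex $\tau$.
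\begin{itemize}
\item[(L1)] $\deg_\tau 1=0$.
\item[(L2)] If $x$ is a function on $\lk\tau$ with $\deg_\tau x=0$, then $\langle x,x\rangle_\tau\le0$, and equality implies that $x$ is numerically trivial on $\tau$.
\end{itemize}
\end{definition}

These data and conditions are local, so they lift to every covering of $X$.

\begin{lemma}
\label{lem:orth}
Let $P,x$ be functions on the link of a vertex $v$. Suppose that $P\ge0$, $P\ne0$, $\langle P,P\rangle_v\ge0$ and $\langle P,x\rangle_v=0$. Put $\lambda=\deg_vx/\deg_vP$. Then $\langle x,x\rangle_v\le0$. If equality holds, then $x-\lambda P$ is numerically trivial on $v$, and $\lambda\langle P,P\rangle_v=0$.
\end{lemma}

\begin{proof}
The function $x-\lambda P$ has degree $0$ and square $\langle x,x\rangle_v+\lambda^2\langle P,P\rangle_v$. Apply (L2).
\end{proof}

\subsection{Dual complexes}
Let $R$ be a discrete valuation ring with algebraically closed residue field. Let $\cY$ be a regular, flat, projective $R$-scheme. Assume that its special fiber $\sum m_vD_v$ is connected and has simple normal crossing support. Blowing up the strata subdivides the dual complex barycentrically, so we may assume that each nonempty $D_\tau=\bigcap_{v\in\tau}D_v$ is irreducible. The dual complex is then the simplicial complex $X=\{\tau\mid D_\tau\ne\emptyset\}$.

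We use the Hodge index theorem in the following form, valid in every characteristic \cite[\S7]{Kl}. Let $L$ be ample on a smooth projective variety of dimension $n\ge2$, and let $D$ be a real divisor with $D\cdot L^{n-1}=0$. Then $D^2\cdot L^{n-2}\le0$, with equality only if $D$ is numerically equivalent to zero.

\begin{proposition}
\label{prop:dual}
The dual complex $X$ is Lorentzian, with integer weights.
\end{proposition}

\begin{proof}
Fix an ample line bundle $L$ on $\cY$. Put $m_\tau=\prod_{v\in\tau}m_v$ and $n_\tau=\dim D_\tau$. For a function $x$, put $D_x=\sum x(v)m_vD_v$. Define
\[
w_\tau=m_\tau\,(L^{n_\tau}\cdot D_\tau),\qquad
\deg_\tau x=m_\tau\,(D_x\cdot L^{n_\tau-1}\cdot D_\tau),
\]
where $\deg_\tau=0$ if $n_\tau=0$. By transversality, $\deg_\tau$ has the required shape. Condition (L1) holds because the special fiber is a principal divisor.

If $n_\tau\ge2$, then $\langle x,y\rangle_\tau=m_\tau(D_x\cdot D_y\cdot L^{n_\tau-2}\cdot D_\tau)$, and (L2) follows from the Hodge index theorem on $D_\tau$. If $n_\tau\le1$, then $\deg_\eta=0$ for all $\eta\supsetneq\tau$, and (L2) is automatic.
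\end{proof}

\subsection{The spectral threshold}
Let $X$ be a finite connected pure $2$-complex with positive weights $w_\tau$ on its triangles. These weights define a reversible random walk on each vertex link. Let $M_v$ be its transition operator.

\begin{proposition}
\label{prop:zuk}
If the second largest eigenvalue of each $M_v$, counted with multiplicity, is at most $1/2$, then $X$ is Lorentzian.
\end{proposition}

\begin{proof}
For an edge $e$, put $w_e=\sum_{\tau\supset e}w_\tau$ and $a_{e,v}=-w_e/2$. Put $a_{v,v}=-\sum_{e\ni v}w_e$, and $\deg_\tau=0$ for triangles. Then (L1) holds, and (L2) needs checking only at vertices. For $x$ on $\lk v$ we have $\deg_{vu}x=w_{vu}\,(M_vx-x/2)(u)$. So if $x$ has mean zero, then $\langle x,x\rangle_v\le0$, with equality only if $M_vx=x/2$.
\end{proof}

\section{Bieri--Neumann--Strebel--Renz invariants}
\label{sec:bnsr}

Let $G=\pi_1(X)$ act on $\wX$ on the left, and put $C=C_*(\wX;\R)$. For a nonzero $\chi\colon G\to\R$, the Novikov ring $\Lambda_\chi$ consists of the formal sums $\sum a_gg$ with $a_g\in\R$ whose support meets each set $\{\chi\le t\}$ in a finite set. We take the Novikov criterion of \cite{Bi,FGS,Fi} as our definition:
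\[
\Sigma^q(X;\R)=\{\chi\in\rS(H^1(X;\R))\mid H_i(\Lambda_\chi\otimes_{\R G}C)=0\text{ for all }i\le q\}.
\]
The integral invariant $\Sigma^q(X;\Z)$ is defined in the same way, and is contained in $\Sigma^q(X;\R)$. For $q=1$, both equal the invariant $\Sigma^1(G)$ of \cite{BNS}. Other conventions in the literature differ from ours by the antipodal map.

We use three standard facts about $\Sigma^1$; see \cite{BNS,BR}.
\begin{itemize}
\item[(S1)] Suppose $f$ is a function on $\wX$ with $f(gv)=f(v)+\chi(g)$. If the complexes $\wX_{>t}$ are connected, then $\chi\in\Sigma^1(G)$.
\item[(S2)] If $\chi$ factors through an epimorphism onto a free product of two nontrivial groups, then $\chi\notin\Sigma^1(G)$.
\item[(S3)] An epimorphism $\chi\colon G\to\Z$ has finitely generated kernel if and only if $\pm\chi\in\Sigma^1(G)$.
\end{itemize}

For a representation $\sigma$ and a character $\rho$, we let $g$ act on row vectors on the right by $\rho(g)\sigma(g)$. If $V$ is this module, then $H_*(X;L_\sigma\otimes L_\rho)$ is the homology of $V\otimes_{\Z G}C_*(\wX;\Z)$.

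\section{Harmonic cochains on ascending links}
\label{sec:harm}

From now on $X$ is Lorentzian.

\subsection{A Bochner formula}
For a function $h$ and a simplex $\tau$, write $h_\tau=\prod_{v\in\tau}h(v)$. Cochain complexes of links are augmented, with the empty simplex in degree $-1$.

\begin{lemma}
\label{lem:bochner}
\leavevmode
\begin{enumerate}
\item Let $\beta$ be a nonempty simplex of $\wX$, and let $h\ge0$ be a function vanishing on $\beta$. Let $U$ be the full subcomplex of $\lk\beta$ on $\{h>0\}$, and let $\alpha$ be a $k$-cocycle on $U$, with $k\ge0$. For an oriented $(k-1)$-simplex $\tau$ of $U$, put $x_\tau(v)=h(v)\alpha(v\tau)$ for $v\in\lk_U\tau$. Then
\[
\sum_{\dim\tau=k-1}h_\tau\,\langle x_\tau,x_\tau\rangle_{\beta\tau}
=\sum_{\dim\eta=k}h_\eta\,\alpha(\eta)^2\deg_{\beta\eta}h,
\]
where both sums run over simplices of $U$.
\item Let $\alpha$ be a square-summable $1$-cocycle on a covering of $X$, and put $x_v(u)=\alpha(vu)$ for $u\in\lk v$. Then $\sum_v\langle x_v,x_v\rangle_v=0$.
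\end{enumerate}
\end{lemma}

\begin{proof}
Expand the left side of (1) using \eqref{eq:form}. The diagonal terms give
\[
\sum_\eta h_\eta\,\alpha(\eta)^2\sum_{v\in\eta}a_{\beta\eta,v}\,h(v).
\]
Group the other terms by the $(k+1)$-simplex $\zeta=uv\tau$. Write $d\alpha(\zeta)=\sum_{u\in\zeta}\epsilon_u$, where $\epsilon_u=\pm\alpha(\zeta\setminus u)$. Then $\alpha(u\tau)\alpha(v\tau)=-\epsilon_u\epsilon_v$. Since $\sum\epsilon_u=0$, the contribution of $\zeta$ is
\[
-w_{\beta\zeta}\,h_\zeta\sum_{u\ne v}\epsilon_u\epsilon_v
=w_{\beta\zeta}\,h_\zeta\sum_{u\in\zeta}\alpha(\zeta\setminus u)^2.
\]
The sum over $\zeta$ equals
\[
\sum_\eta h_\eta\,\alpha(\eta)^2\sum_{u\in\lk(\beta\eta)}w_{\beta\eta u}\,h(u).
\]
Adding the diagonal terms proves (1), because $h$ vanishes on $\beta$.

For (2), make the same computation with $\beta=\emptyset$, $h=1$ and $k=1$. The sums converge absolutely, since the data are lifted from a finite complex. The right side vanishes by (L1).
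\end{proof}

\subsection{The harmonic height function}
Each $\chi\in H^1(X;\R)$ has a unique cocycle representative that minimizes $\sum_e w_e\alpha(e)^2$. It depends linearly on $\chi$, and this linear map is rational if the weights are. Its lift to $\wX$ is $df$, where $f(gv)=f(v)+\chi(g)$. We call $f(v)$ the \emph{height} of $v$.

\begin{lemma}
\label{lem:pluri}
We have $\deg_\tau f=0$ for every nonempty simplex $\tau$ of $\wX$.
\end{lemma}

\begin{proof}
Put $x_v=f-f(v)$ on $\lk v$. Minimality gives $\deg_vx_v=0$, so $\langle x_v,x_v\rangle_v\le0$. By Lemma~\ref{lem:bochner}(2), these numbers sum to zero over the vertices of $X$. Hence each $x_v$ is numerically trivial on $v$. For $v\in\tau$, condition (L1) gives $\deg_\tau f=\deg_\tau x_v=0$.
\end{proof}

\subsection{The key proposition}
A nonempty simplex $\beta$ is \emph{level} if $f$ takes a constant value $c$ on it. Its \emph{ascending link} $U_\beta$ is the full subcomplex of $\lk\beta$ on $\{f>c\}$. Put $h=\max(f-c,0)$. For $k\ge0$, give the $k$-cochains on $U_\beta$ the norm
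\[
\|\alpha\|^2=\sum_\eta w_{\beta\eta}\,h_\eta\,\alpha(\eta)^2.
\]
A cochain is \emph{harmonic} if it is a cocycle orthogonal to all coboundaries. In degree $-1$, every cocycle is harmonic. The space $\cH_\beta$ of harmonic cochains maps isomorphically onto $\widetilde H^*(U_\beta;\R)$. In the notation of Lemma~\ref{lem:bochner}(1), a cocycle of degree $k\ge0$ is harmonic if and only if
\begin{equation}
\label{eq:coclosed}
\deg_{\beta\tau}x_\tau=0\quad\text{for all $(k-1)$-simplices $\tau$ of $U_\beta$}.
\end{equation}

\begin{proposition}
\label{prop:key}
Let $\beta$ be a level simplex of height $c$, and let $\alpha\in\cH_\beta$.
\begin{enumerate}
\item If $\eta\in U_\beta$ and $\lk(\beta\eta)$ has a vertex of height less than $c$, then $\alpha(\eta)=0$.
\item If $\beta'\supseteq\beta$ is level, then the restriction of $\alpha$ to $U_{\beta'}$ lies in $\cH_{\beta'}$.
\end{enumerate}
\end{proposition}

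\begin{proof}
Put $h'=\max(c-f,0)$, so that $h-h'=f-c$. Let $\eta\in U_\beta$ be a simplex, possibly empty. Then $h'$ vanishes on $\beta\eta$. So Lemma~\ref{lem:pluri} and (L1) give
\begin{equation}
\label{eq:nef}
\deg_{\beta\eta}h=\deg_{\beta\eta}h'=\sum_{u\in\lk(\beta\eta)}w_{\beta\eta u}\,h'(u)\ge0.
\end{equation}
The inequality is strict exactly when $\lk(\beta\eta)$ has a vertex below height $c$.

Suppose first that $\alpha\ne0$ has degree $-1$. Then $U_\beta$ has no vertices, and neither does $U_{\beta'}$. This gives (2). Also $\deg_\beta h=0$, which gives (1).

Now let $\alpha$ have degree $k\ge0$. In Lemma~\ref{lem:bochner}(1), each term on the left is at most $0$, by \eqref{eq:coclosed} and (L2). Each term on the right is at least $0$, by \eqref{eq:nef}. So all terms vanish. The vanishing on the right is assertion (1).

The vanishing on the left shows that $x_\tau$ is numerically trivial on $\beta\tau$. Hence $\deg_{\beta'\tau}x_\tau=0$ for $\tau\in U_{\beta'}$. Since $x_\tau$ vanishes on $\beta'\tau$, this is condition \eqref{eq:coclosed} for the restriction of $\alpha$ to $U_{\beta'}$.
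\end{proof}

\section{The splitting of the Novikov complex}
\label{sec:split}

\subsection{The local complexes}
Fix $\chi\ne0$ and its harmonic height function $f$. A \emph{plateau} is a connected component of the subcomplex of level simplices of $\wX$. It may be a single vertex. There are finitely many $G$-orbits of plateaus. The stabilizer $G_K$ of a plateau $K$ acts cocompactly on $K$ and lies in $\ker\chi$.

Every simplex of $\wX$ is uniquely a join $\beta\eta$, where $\beta$ is its lowest face and $\eta\in U_\beta$ is possibly empty. Therefore
\[
C=\bigoplus_{\beta\text{ level}}\beta*\widetilde C_*(U_\beta;\R).
\]
Write $\partial=\partial_0+\partial_1+\partial_2$. Here $\partial_0$ deletes a vertex of $\eta$, the operator $\partial_1$ deletes a vertex of $\beta$ when $\dim\beta\ge1$, and $\partial_2$ deletes $\beta$ when it is a vertex. The first two operators preserve the height of the lowest face. The third raises it by at least $\varepsilon$, the least nonzero value of $|df|$ on an edge.

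Let $\gr C$ be the module $C$ with differential $\partial_0+\partial_1$. Let $C_K\subseteq\gr C$ be spanned by the simplices whose lowest face lies in the plateau $K$. Then
\begin{equation}
\label{eq:gr}
\gr C=\bigoplus_{c}C_*(\wX_{\ge c},\wX_{>c};\R)=\bigoplus_{K\bmod G}\R G\otimes_{\R G_K}C_K.
\end{equation}

\subsection{Main results}

\begin{theorem}
\label{thm:split}
The complexes $\Lambda_\chi\otimes_{\R G}C$ and $\Lambda_\chi\otimes_{\R G}\gr C$ are chain homotopy equivalent over $\Lambda_\chi$. Hence, for every right $\Lambda_\chi$-module $V$,
\begin{equation}
\label{eq:local}
H_i(V\otimes_{\R G}C)\cong\bigoplus_{K\bmod G}H_i(V\otimes_{\R G_K}C_K).
\end{equation}
\end{theorem}

\begin{proof}
Let $Z_\beta\subseteq\widetilde C_*(U_\beta;\R)$ be the annihilator of $\cH_\beta$. It contains all boundaries, so it is a subcomplex. It is acyclic, because $\cH_\beta\to\widetilde C^*(U_\beta;\R)$ is a quasi-isomorphism. Put $Z=\bigoplus_\beta\beta*Z_\beta$. Since $G$ permutes the level simplices freely, $Z$ and $C/Z$ are finitely generated free $\R G$-modules. We have
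\[
\partial_0C\subseteq Z,\qquad \partial_1Z\subseteq Z,\qquad \partial_2C\subseteq Z.
\]
The first inclusion holds because harmonic cochains are closed. The second is dual to Proposition~\ref{prop:key}(2), and the third is Proposition~\ref{prop:key}(1).

So $Z$ is a subcomplex of both $C$ and $\gr C$. The two quotient complexes coincide: both are $C/Z$, with the differential induced by $\partial_1$. It remains to show that $\Lambda_\chi\otimes_{\R G}Z$ is contractible for both differentials.

Choose a $G$-equivariant contraction $s$ of $(Z,\partial_0)$ that preserves each summand $\beta*Z_\beta$. Let $\delta$ be either $\partial_1$ or $\partial_1+\partial_2$. Then
\[
(\partial_0+\delta)s+s(\partial_0+\delta)=1+N,\qquad N=\delta s+s\delta.
\]
Each component of $N$ either raises the height of the lowest face by at least $\varepsilon$, or keeps that height and lowers the dimension of the lowest face. So $N^{\dim X+1}$ raises the height by at least $\varepsilon$, and $\sum_{k\ge0}(-N)^k$ converges over $\Lambda_\chi$. The null-homotopic chain map $1+N$ is therefore invertible, and the complex is contractible.

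Formula \eqref{eq:local} follows by tensoring with $V$ and using \eqref{eq:gr}.
\end{proof}

\begin{corollary}
\label{cor:sigma}
We have $\chi\in\Sigma^q(X;\R)$ if and only if $H_i(\wX_{\ge c},\wX_{>c};\R)=0$ for all $c$ and all $i\le q$. Hence $\Sigma^q(X;\R)$ is a union of faces of the arrangement defined by the linear forms $\chi\mapsto df(e)$, where $e$ runs over the edges of $X$.
\end{corollary}

\begin{proof}
By \eqref{eq:gr}, the stated condition says that $H_{\le q}(C_K)=0$ for every plateau $K$. If it holds, the free complex $C_K$ has a chain contraction through degree $q$. Then \eqref{eq:local}, with $V=\Lambda_\chi$, gives $\chi\in\Sigma^q(X;\R)$.

Conversely, a Novikov series has only finitely many terms in $G_K\subseteq\ker\chi$. So $\R G_K$ is a direct summand of $\Lambda_\chi$ as a right $\R G_K$-module. By \eqref{eq:local}, $H_i(C_K)$ is a direct summand of $H_i(\Lambda_\chi\otimes_{\R G}C)$.

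Finally, the complex $\gr C$ depends only on the signs $+,-,0$ of $df$ on the edges of $X$.
\end{proof}

Together with Proposition~\ref{prop:dual}, this proves Theorem~\ref{thm:A}.

\begin{corollary}
\label{cor:generic}
If $df$ vanishes on no edge, the following are equivalent:
\begin{enumerate}
\item $\chi\in\Sigma^q(X;\R)$;
\item $\widetilde H_{i}(U_v;\R)=0$ for every vertex $v$ and every $i<q$;
\item $\VV^i(X,\C)$ is nowhere dense in $\Hom(G,\C^\times)$ for every $i\le q$.
\end{enumerate}
\end{corollary}

\begin{proof}
The plateaus are single vertices, so (1) and (2) are equivalent by Corollary~\ref{cor:sigma}. Put $n_i=\sum_{v\bmod G}\dim\widetilde H_{i-1}(U_v;\R)$. Choose an integral class $\psi$ whose harmonic representative has the same signs as $df$.

For any character $\rho$, the rule $g\mapsto\rho(g)t^{\psi(g)}$ makes $\C(\!(t)\!)$ a $\Lambda_\psi$-module. By \eqref{eq:local}, the $i$-th homology with these coefficients has dimension $n_i$. So $\dim H_i(X;L_{\rho z^\psi})\ge n_i$ for all $z\in\C^\times$, with equality for all but finitely many $z$. Thus $\VV^i(X,\C)$ is the whole character group if $n_i>0$, and is nowhere dense if $n_i=0$.
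\end{proof}

\section{Twisted homology jump loci}
\label{sec:jump}

We apply \eqref{eq:local} to the valued modules of \cite{PS,LS}. The right side of that formula sees only the restrictions of $V$ to the groups $G_K$.

\begin{theorem}
\label{thm:linear}
For every $\sigma\colon G\to\GL_r(\C)$, each irreducible component $Y$ of $\VV^i_d(X,L_\sigma)$ is a translated subtorus.
\end{theorem}

\begin{proof}
Let $T$ be the identity component of the stabilizer of $Y$ in $\Hom(G,\C^\times)$. Let $\rho\colon G\to\C(Y)^\times$ be the generic point of $Y$. Suppose that $Y$ is not a coset of $T$. Then there is an element $g\in G$, killed by every character in $T$, such that the function $\rho(g)$ on $Y$ is not constant.

Choose a discrete valuation $\upsilon$ of $\C(Y)$, trivial on $\C$, with $\upsilon(\rho(g))\ne0$. Let $\mathbb K$ be the completion, and put $\chi=\upsilon\circ\rho\colon G\to\Z$. For $z\in\C^\times$, let $V_z$ be $\mathbb K^r$ with the action $\sigma\otimes\rho z^\chi$. The entries of the matrix by which $\gamma\in G$ acts have valuation at least $\chi(\gamma)$. So Novikov series converge, and $V_z$ is a $\Lambda_\chi$-module.

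Since $G_K\subseteq\ker\chi$, the restriction of $V_z$ to $G_K$ does not depend on $z$. By \eqref{eq:local},
\[
\dim_{\mathbb K}H_i(X;V_z)=\dim_{\mathbb K}H_i(X;V_1)\ge d.
\]
Hence $z^\chi Y\subseteq\VV^i_d(X,L_\sigma)$ for all $z$. The union of these translates is irreducible and contains $Y$, so it equals $Y$. Therefore $z^\chi\in T$ for all $z$. This contradicts $\chi(g)\ne0$.
\end{proof}

\section{A non-archimedean Delzant theorem}
\label{sec:one}

Fix $\chi\ne0$ and its harmonic height function $f$. In this section we work in the $2$-skeleton of $\wX$, over which we extend $f$ affinely. A \emph{leaf} is a connected component of a level set of $f$. We write $G_A$ for the stabilizer of an object $A$.

\subsection{Plateaus and rims}
For a vertex $v$, let $P_v$ and $N_v$ be the positive and negative parts of $f-f(v)$ on $\lk v$. By Lemma~\ref{lem:pluri}, $P_v-N_v$ is numerically trivial on $v$. So $P_v\ne0$ if and only if $N_v\ne0$, and in that case we call $v$ \emph{active}. Moreover,
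\[
\langle P_v,P_v\rangle_v=\langle P_v,N_v\rangle_v\ge0.
\]
This number is positive exactly when some triangle at $v$ has one vertex above $v$ and one below. Hence a plateau is a leaf if and only if $\langle P_v,P_v\rangle_v=0$ at all its vertices.

For a level edge $e=vv'$, we have $\deg_eP_v=\deg_eP_{v'}=\deg_eN_v\ge0$. This number is positive exactly when $e$ lies in a triangle that is not level. In that case we call $e$ \emph{active}. A \emph{rim} is a connected component of the graph of active vertices and active edges. Every plateau contains a rim, and the stabilizer of a rim acts cocompactly on it.

\begin{lemma}
\label{lem:rims}
If a plateau $K$ contains more than one rim, then $K$ is a leaf, and the stabilizers of its rims are commensurable.
\end{lemma}

\begin{proof}
Fix a rim $F\subseteq K$ and put $H=G_F$. Consider the $H$-invariant functions $\phi$ from the vertices of $K$ to $[0,1]$ that equal $1$ on $F$ and $0$ on all other rims. The indicator function of $F$ has finite energy $\sum_{e\in H\backslash K}w_e\,d\phi(e)^2$. By pointwise compactness and Fatou's lemma, some $\phi$ has least energy.

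Let $\alpha$ equal $d\phi$ on the edges of $K$ and $0$ on all other edges. If a triangle has exactly one edge in $K$, then that edge is active, and $d\phi$ vanishes on it. So $\alpha$ is a square-summable cocycle on $H\backslash\wX$. Put $x_v(u)=\alpha(vu)$.

At an inactive vertex of $K$, minimality gives $\deg_vx_v=0$. At an active vertex, $x_v$ is supported on inactive level edges, so $\langle P_v,x_v\rangle_v=0$. By (L2) and Lemma~\ref{lem:orth}, $\langle x_v,x_v\rangle_v\le0$ at every vertex. By Lemma~\ref{lem:bochner}(2), equality holds everywhere. So at each active vertex of $K$, the function $x_v-\lambda_vP_v$ is numerically trivial on $v$, where
\[
\lambda_v=\deg_vx_v/\deg_vP_v,\qquad \lambda_v\langle P_v,P_v\rangle_v=0.
\]
For an active edge $e=vv'$ we have $\deg_ex_v=\deg_ex_{v'}$, since $\alpha$ is a cocycle vanishing on $e$. Hence $\lambda_v=\lambda_{v'}$, and $\lambda$ is constant on each rim.

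Suppose that $\lambda=0$ on $F$. Since $x_v\le0$ there, all neighbors of $F$ in $K$ have $\phi=1$. By the maximum principle at inactive vertices, $\phi=1$ on all of $K$. This is impossible, because $K$ has a second rim. So $\lambda\ne0$ on $F$, and $\langle P_v,P_v\rangle_v=0$ there. As $F$ was arbitrary, $K$ is a leaf.

Now let $F'\ne F$ be a rim joined to $F$ by a path in $K$ whose interior vertices are inactive. By the minimum principle, $\phi>0$ at those interior vertices. So $\lambda>0$ at the end of the path, and hence on all of $F'$. Thus $\deg_vx_v$ is bounded away from zero on $F'$. Since $\alpha$ is square-summable, $F'$ has finite image in $H\backslash\wX$. So $G_F\cap G_{F'}$ has finite index in $G_{F'}$, and by symmetry also in $G_F$. Any two rims of $K$ are connected by a chain of such pairs.
\end{proof}

An \emph{ascending edge} of a plateau $K$ joins a vertex of $K$ to a higher vertex. Divide these edges into \emph{classes}, using the equivalence relation generated by lying in a common triangle. Do the same for descending edges.

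\begin{lemma}
\label{lem:classes}
If a plateau $K$ has more than one ascending class, or more than one descending class, then $K$ is a leaf. The stabilizers of all classes of $K$ are commensurable.
\end{lemma}

\begin{proof}
Each ascending class $A$ issues from a single rim $F$. For $v\in F$, write $P_v=\sum_AP_v^A$ according to the classes. Distinct summands are orthogonal, and
\[
\langle P_v^A,P_v^A\rangle_v=\langle P_v^A,P_v\rangle_v=\langle P_v^A,N_v\rangle_v\ge0.
\]
If two summands are nonzero, Lemma~\ref{lem:orth} shows that both have square zero, and that they are numerically proportional with positive ratio. So in all cases, each nonzero $P^A_v$ is numerically a positive multiple of $P_v$.

Suppose $P_v^A\ne0$, and let $vv'$ be an active edge. Then $\deg_{vv'}P_v^A>0$, so there is a triangle $vv'u$ with $vu\in A$. Hence $v'u\in A$. Thus every class issuing from $F$ occurs at every vertex of $F$. It follows that there are finitely many such classes, so their stabilizers have finite index in $G_F$. If there are at least two, then $\langle P_v,P_v\rangle_v=0$ on all of $F$.

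The same argument applies to descending classes. Lemma~\ref{lem:rims} completes the proof.
\end{proof}

\subsection{The tree of leaves}

\begin{proposition}
\label{prop:tree}
If $\chi\notin\Sigma^1(G)$, then $G$ acts cocompactly and without inversions on a simplicial tree, in such a way that the vertex stabilizers lie in $\ker\chi$ and the edge stabilizers are finitely generated and pairwise commensurable.
\end{proposition}

\begin{proof}
\emph{Step 1: some plateau is a leaf.}
Suppose not. By Lemma~\ref{lem:classes}, every plateau has one ascending class. So any two upper neighbors of a plateau of height $c$ are joined by a path at heights at least $c+\varepsilon$. Take an edge path between two vertices of $\wX_{>t}$. If its least height is $c\le t$, replace each maximal subpath of height $c$ by such a detour. After finitely many steps the path lies in $\wX_{>t}$. By (S1), $\chi\in\Sigma^1(G)$, a contradiction.

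\emph{Step 2: the sides of a leaf.}
Let $L$ be a leaf of height $c$. Consider the edges that meet $L$ and rise above $c$. Their classes, under the relation generated by lying in a common triangle, are the \emph{upper sides} of $L$. Define \emph{lower sides} in the same way.

A leaf consists of plateaus and interior points of edges, joined by arcs across triangles. If $L$ is not itself a plateau, then each plateau in it has one ascending and one descending class, by Lemma~\ref{lem:classes}. The two ends of an arc determine the same upper side and the same lower side. So such a leaf has exactly one upper side and one lower side.

\emph{Step 3: bands.}
Call a leaf $L$ \emph{cocompact} if $G_L\backslash L$ is compact. Let $L$ be a cocompact leaf of height $c$, and let $A$ be an upper side. Then $G_A\subseteq\ker\chi$ has finitely many orbits on $A$. So the top vertices of the edges in $A$ have a least height $c'>c$.

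Each triangle containing an edge of $A$ contains exactly two. Hence, for $c<t<c'$, the points of height $t$ on these edges and triangles form a leaf $L_t$. It is a connected graph with vertex set $A$. The union of the $L_t$ is an open set homeomorphic to $L_t\times(c,c')$, which we call a \emph{band}. The set $A$ is a lower side of a leaf $L'$ of height $c'$, and $L'$ contains a vertex.

The leaf $L'$ is again cocompact. This is clear if it is a plateau. Otherwise $A$ is its only lower side, so $G_{L'}=G_A$ has finitely many orbits of arcs and of plateaus in $L'$. The stabilizer of each such plateau lies in $G_{L'}$ and acts cocompactly on it. The same construction applies to lower sides.

\emph{Step 4: the tree.}
Let $\Omega$ be the union of the cocompact leaves that contain a vertex, together with their bands. It is open, and it is nonempty by Step 1. There are finitely many orbits of these leaves and bands, and the closure of each band lies in $\Omega$. So $G\backslash\Omega$ is compact, and $\Omega$ is closed. Hence $\Omega$ is the whole $2$-skeleton.

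Let $T$ be the graph whose vertices are these leaves and whose edges are the bands. Each band separates, because $\wX$ is simply connected. So $T$ is a tree. The group $G$ acts on it cocompactly and preserves the upward orientation of its edges. The vertex stabilizers preserve heights, so they lie in $\ker\chi$. An edge stabilizer acts freely and cocompactly on the connected graph $L_t$, so it is finitely generated. Edges with a common vertex have commensurable stabilizers, by Step 2 and Lemma~\ref{lem:classes}.
\end{proof}

\subsection{The structure of $\Sigma^1$}

\begin{theorem}
\label{thm:delzant}
The set $\Sigma^1(G)^{\compl}$ is the disjoint union of a finite set of rational points and finitely many spheres $\rS(W_j)$, where $W_j=p_j^*H^1(F_{r_j};\R)$ for an epimorphism $p_j\colon G\to F_{r_j}$ with $r_j\ge2$.
\end{theorem}

\begin{proof}
Let $\chi\notin\Sigma^1(G)$, and let $T$ be the tree of Proposition~\ref{prop:tree}. The quotient of $G$ by the subgroup generated by the vertex stabilizers is the free group $\pi_1(G\backslash T)$, and $\chi$ factors through it. So $\Sigma^1(G)^{\compl}$ is covered by the countably many subspaces $p^*H^1(F_r;\R)$, where $p\colon G\to F_r$ is onto and $r\ge1$.

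By Corollary~\ref{cor:sigma}, $\Sigma^1(G)^{\compl}$ is the set of rays in a finite union of convex cones. By Baire's theorem, each cone lies in one of these subspaces. Those with $r=1$ are rational lines. Those with $r\ge2$ are disjoint from $\Sigma^1(G)$, by (S2). This gives the required union, and we may assume that no $W_j$ contains another.

For disjointness, let $\chi\in W_j$ be nonzero, with tree $T$. Let $\overline G$ be the quotient of $G$ by the subgroup generated by the edge stabilizers, and put $W=H^1(\overline G;\R)$. We show that $W_j=W$. Since $W$ depends only on $\chi$, this suffices.

The image under $p_j$ of an edge stabilizer is finitely generated and commensurated in $F_{r_j}$. It has infinite index, since $\chi$ vanishes on it. A nontrivial finitely generated subgroup of a free group has finite index in its commensurator \cite{KSh}. So the image is trivial, and $W_j\subseteq W$.

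The group $\overline G$ is the free product of $\pi_1(G\backslash T)\ne1$ with quotients of the vertex groups. As $\dim W\ge2$, it is a nontrivial free product. By (S2), $\rS(W)\subseteq\Sigma^1(G)^{\compl}$. Hence $W\subseteq W_k$ for some $k$, and so $W_j=W$.
\end{proof}

By (S3), if $G$ does not map onto $F_2$, then all but finitely many epimorphisms $G\to\Z$ have finitely generated kernel.

\begin{corollary}
\label{cor:alex}
Suppose that $b=b_1(G)\ge3$ and that $G$ does not map onto $F_b$. Let $\sigma$ be a finite-dimensional representation of $G$ over any field. Then, up to a unit, the first twisted Alexander polynomial $\Delta^\sigma(X)$ is a nonzero polynomial in a single monomial. It equals $1$ unless $G$ maps onto $F_{b-1}$.
\end{corollary}

\begin{proof}
We may assume that the field is algebraically closed, and give it the trivial valuation. By \cite[Prop.~2.3 and the main theorem]{LS}, the zero set of $\Delta^\sigma(X)$ lies in $\VV^1(X,L_\sigma)$, and the rays in the tropicalization of this locus lie, up to sign, in $\Sigma^1(G)^{\compl}$. No $W_j$ is the whole space, so $\Delta^\sigma(X)\ne0$.

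Each edge of the Newton polytope of $\Delta^\sigma(X)$ has a normal cone of dimension $b-1\ge2$, which must span some $W_j$. Two hyperplanes in $\R^b$ meet nontrivially, so at most one $W_j$ is a hyperplane. Hence the Newton polytope is a segment or a point. It is a point if no $W_j$ is a hyperplane.
\end{proof}

\subsection{An example}

\begin{example}
\label{ex:DL}
Fix a prime $p$. Take three $(p+1)$-regular trees, with height functions $h_1,h_2,h_3$ for which every vertex has $p$ upper neighbors and one lower neighbor. Let $D$ be the subset $h_1+h_2+h_3=0$ of their product. The cubes of the product cut $D$ into triangles. The ascending and descending links of $h_1+h_2+h_3$ are simply connected, so $D$ is simply connected \cite{BB}. The group
\[
\Gamma=\F_p[t^{\pm1},(1+t)^{-1}]\rtimes\Z^2
\]
acts simply transitively on the vertices of $D$ \cite{BNW}. Here $\Z^2$ acts by multiplication by $t$ and $1+t$. Since $\Gamma$ is residually finite, it has a subgroup $G$ of finite index such that $D\to X=G\backslash D$ is a covering of simplicial complexes.

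A neighbor of a vertex is obtained by moving up in one tree and down in another. So each link consists of six blocks of $p$ vertices, arranged in a hexagon. Consecutive blocks are joined alternately by a perfect matching and by a complete bipartite graph. These two kinds of edges correspond to the two kinds of triangles in $D$, which we give weights $p$ and $1$, respectively.

On functions constant on blocks, the random walk is that of the hexagon. On functions with mean zero on each block, its eigenvalues are $\pm1/2$. So its second eigenvalue is $1/2$, and $X$ is Lorentzian by Proposition~\ref{prop:zuk}.

By \cite{BSt}, the set $\Sigma^1(G)^{\compl}$ consists of three points, given by the places $0,-1,\infty$ of $\F_p(t)$. No two of them are antipodal. Thus the set $E$ in Theorem~\ref{thm:C} need not be symmetric.

The affine action of $G$ on $\F_p(t)$ has no fixed point. So its linear part, up to inversion, parametrizes a curve in $\VV^1(X,\overline{\F}_p)$. This curve is an irreducible component, by the tropical bound. It tropicalizes to three rays, so it is not a translated subtorus. Hence Theorem~\ref{thm:B} requires coefficients of characteristic zero.
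\end{example}

\end{document}
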